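\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\Peq}{\mathbb{P}_{\mathrm{eq}}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\zs}{z^{\sharp}}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\In}{In}
\DeclareMathOperator{\Mean}{Mean}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The adiabatic piston]{Two-stage relaxation of the adiabatic piston in ideal gas}
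\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a macroscopic piston separating two ideal gases in an isolated cylinder relaxes in two stages. There are $n$ point particles of fixed total mass. They collide elastically with the piston and reflect diffusely from two end walls of finite heat capacity. As $n\to\infty$, the pressures equalize in time of order one. On the time scale $n$ the piston then drifts towards the hotter gas until the temperatures equalize. We derive the differential equation for this drift and compute the heat conductance of the piston, with all recollisions included. The mass of the piston and the initial pressures and temperatures are arbitrary.
\end{abstract}

\maketitle

\section{Introduction}

Burdzy and Ma\l ecki \cite{BM} derived Archimedes' principle for a ball moving among $n$ point particles of fixed total mass. Their theorem concerns the stationary regime. It does not say how a body released away from equilibrium gets there, or how long this takes. That dynamical question is best known as the piston problem, which is named in \cite{BM} as the closest relative of their model. We will study it in their scaling.

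A piston with no internal structure divides an isolated cylinder into two chambers filled with gas. While it is clamped, it conducts no heat. What happens when it is released? Thermodynamics predicts equal pressures but does not determine the final position \cite{Ca}. Feynman \cite{Fe} and others argued that the fluctuations of the piston slowly carry heat, so that a fast approach to mechanical equilibrium is followed by a slow drift to thermal equilibrium. Lieb \cite{Li} included the question in his list of open problems in statistical mechanics. To our knowledge, the second stage has not been derived from the particle dynamics in a finite container.

We will prove both stages and identify the equation of the second one. In our model the particles and the piston obey Newton's laws, and randomness enters the dynamics only at the two end walls. There a particle leaves in a Lambertian direction, as in \cite{BM}, after exchanging energy with the wall. Each wall has a finite heat capacity and belongs to its chamber. The total energy is conserved, and it can pass between the chambers only through the motion of the piston.

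The main difficulty is the length of the second stage. Each particle hits the piston about $n$ times. The velocity of the piston is of order $n^{-1/2}$, and the heat flux is quadratic in fluctuations of that size. Moreover, slow particles return after arbitrarily long delays which depend sensitively on the path of the piston. We will avoid following trajectories for long times. The particles leaving a wall define a martingale, and in equilibrium the particles arriving at it define a martingale in reversed time. Exponential bounds for both survive out of equilibrium for times of order $n$. Comparing the two shows that the time integral of the squared velocity of the piston stays bounded over the whole second stage. This is enough to justify linearization.

\subsection{Literature review}

Heat transfer by a piston between infinite reservoirs was computed in Markovian and kinetic approximations in \cite{Le,GP}. Gruber, Pache and Lesne \cite{GPL} obtained an equation for the second stage in a finite cylinder from three unproved assumptions on the gas near the piston. See \cite{Kh} for a later kinetic treatment. We recover the conductance of \cite{GPL} as the limit of ours for a light piston.

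Earlier rigorous results are of three kinds. The papers \cite{Ho,DGL,Ch} treat an infinite gas, in which recollisions are negligible. Chernov, Lebowitz and Sinai \cite{CLS} treat a finite container with specular walls, over a time in which each particle hits the piston at most twice. The papers \cite{NS,Wr} fix the number of particles, let the mass of the piston grow, and obtain undamped oscillations. Relaxation has also been proved in continuum models, for the Navier--Stokes--Fourier system \cite{FMNT} and for the Boltzmann equation near equilibrium \cite{CDL}. These models have no fluctuations. The second stage is analogous to Lenard--Balescu thermalization in mean field systems. For that problem see \cite{DS} (shorter times), \cite{DL} (a simplified hierarchy) and \cite{BL} (a tagged particle in a free gas at equilibrium).

Several of our tools are borrowed. Exponential bounds are transferred from equilibrium as in \cite{KOV}. The joint use of forward and backward martingales goes back to \cite{LZ}. The entropy inequality at a diffuse wall is due to \cite{DG}, and walls which store energy are in the spirit of \cite{EY}. Our conductance has the form of the transmission integrals known for harmonic chains \cite{CL}.

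\subsection{Limitations of the model}

(i) The walls change the speeds of the particles, unlike those in \cite{BM}. This is what gives each gas a temperature. Our results do not cover specular or speed-preserving end walls.

(ii) If the initial pressures differ, we do not prove that the position reached in the first stage has a deterministic limit. The second stage is deterministic given that position. We give no rates of convergence.

(iii) The piston is flat and there is no gravity. We do not treat the floating ball.

\subsection{Organization of the paper}

Section \ref{s2} contains the model and the theorems. The basic probabilistic estimates are in Section \ref{s3}. The first stage is analyzed in Section \ref{s4}. We estimate the force on the piston in Section \ref{s5} and linearize it in Section \ref{s6}. The heat flux is computed in Section \ref{s7}. Section \ref{s8} deals with the long delays and completes the proofs.

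\section{Model and main results}\label{s2}

The container is a cylinder in $\R^3$ with unit length and unit cross-section. The piston has mass $M>0$, position $X\in(0,1)$ and velocity $V$. The chambers have lengths $X_1=X$ and $X_2=1-X$. Chamber $i$ holds $\rho_in$ non-interacting particles of mass $1/n$. Here $\rho_1,\rho_2$ are positive rationals with sum 1, and $n$ is such that $\rho_in$ are integers.

The side wall reflects specularly. Hence a particle is described by its distance $x$ from the end wall of its chamber, by $v=dx/dt$, and by $w$, half the square of its transverse speed. We write $u=|v|$ and $e=u^2/2+w$. Collisions with the piston are elastic. If $V_i=dX_i/dt$ and primes denote values after the collision, then
\begin{equation}\label{coll}
v'=2\bar V-v,\qquad M(V_i'-V_i)=(v-v')/n,\qquad \bar V=(V_i+V_i')/2 .
\end{equation}

End wall $i$ has heat capacity $c_i>0$, temperature $\theta_i(t)$ and energy $c_i\theta_i(t)$. Let $k=c_in$. When a particle with energy $e^-$ reaches the wall at time $t$, we put $\vartheta=\theta_i(t-)+e^-/k$. The particle leaves at once, with $(u,w)$ drawn from
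\begin{equation}\label{wall}
\Lambda^n_\vartheta(du\,dw)=\frac{k+1}{k\vartheta^2}\Big(1-\frac{e}{k\vartheta}\Big)_+^{k-1}u\,du\,dw,
\end{equation}
and $\theta_i(t)=\vartheta-e/k$. This is the microcanonical redistribution of energy between the particle and $k$ oscillators. Given $e$, the variable $u^2/2$ is uniform on $[0,e]$, which is Lambert's law. As $n\to\infty$, \eqref{wall} tends to Maxwell's law of diffuse reflection,
\[
\Lambda_\theta(du\,dw)=\theta^{-2}\exp(-e/\theta)\,u\,du\,dw .
\]
The energy of chamber $i$ is $E_i=c_i\theta_i+\frac1n\sum e$, with the sum over its particles. The total energy $\cE=E_1+E_2+MV^2/2$ is conserved. Let $\kappa_i=c_i+3\rho_i/2$.

Fix $X^0\in(0,1)$ and $\theta_1^0,\theta_2^0>0$. At time 0, the variables $X,V,\theta_1,\theta_2$ are independent and uniform on intervals of length $1/n$ centered at $X^0,0,\theta^0_1,\theta^0_2$. Given these, the particles in chamber $i$ are independent, uniformly distributed, and Maxwellian at temperature $\theta_i^0$. Thus $\cE\to\cE_0=\kappa_1\theta_1^0+\kappa_2\theta_2^0$ in probability.

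For $y\in(0,1)$, define $p(y),\Theta_1(y),\Theta_2(y)$ by
\[
p=\frac{\rho_1\Theta_1}{y}=\frac{\rho_2\Theta_2}{1-y},\qquad \kappa_1\Theta_1+\kappa_2\Theta_2=\cE_0 .
\]
In the \emph{mechanical equilibrium at $y$}, the piston rests at $y$, wall $i$ has temperature $\Theta_i(y)$, and gas $i$ is uniform and Maxwellian at that temperature.

In both theorems, $\lambda>0$ is arbitrary and $t_n$ is any sequence with $t_n\to\infty$ and $t_n/n\to0$.

\begin{theorem}[First stage]\label{th1}
(i) Uniformly in $t\in[t_n,\lambda n]$, in probability, the system is asymptotic to the mechanical equilibrium at $X(t)$. That is, $V(t)$, $\theta_i(t)-\Theta_i(X(t))$ and $E_i(t)-\kappa_i\Theta_i(X(t))$ tend to 0, and so does the weak distance between the empirical distribution of each gas and its equilibrium distribution.

(ii) For $i=1,2$ we have, in probability,
\[
\theta_i(t_n)^{\kappa_i}X_i(t_n)^{\rho_i}\ge\theta_i(0)^{\kappa_i}X_i(0)^{\rho_i}-o(1).
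\]
If the initial pressures are equal, i.e., $\rho_1\theta_1^0/X^0=\rho_2\theta_2^0/(1-X^0)$, then $X(t_n)\to X^0$.
\end{theorem}

Next we define the conductance. Consider a chamber with length $X$, temperature $\theta$, wall capacity $c$, and particle flux $j>0$. In $L^2(\Lambda_\theta)$, let $\Pi_0$ and $\Pi_1$ be the orthogonal projections on the functions $1$ and $\eta=e-2\theta$. For a frequency $\xi\ne0$, let
\begin{equation}\label{imp}
\begin{gathered}
D=\exp(\mathrm i\xi X/u),\qquad W=\Pi_0+\frac{2j}{2j-\mathrm ic\xi}\,\Pi_1,\qquad F=(1-D^2W)^{-1}(2uD),\\
Z(\xi)=4j+\frac{2j}{\theta}\,\Lambda_\theta(uD\,WF).
\end{gathered}
\end{equation}
Since $W$ has rank two, $F$ is found by solving two linear equations. Let $Z_i$ be the function $Z$ for chamber $i$ in the mechanical equilibrium at $y$, where $j=p/\sqrt{2\pi\Theta_i}$. Put
\begin{equation}\label{cond}
\Gamma(y)=\frac1\pi\int_{\R}\frac{\Re Z_1(\xi)\,\Re Z_2(\xi)}{|Z_1(\xi)+Z_2(\xi)-\mathrm iM\xi|^2}\,d\xi .
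\end{equation}

\begin{proposition}\label{pr2}
The function $\Gamma$ is well defined, continuous and strictly positive. Moreover,
\begin{equation}\label{light}
\lim_{M\to0}M\Gamma=\sqrt{8/\pi}\;p\big/\big(\sqrt{\Theta_1}+\sqrt{\Theta_2}\big).
\end{equation}
\end{proposition}

\begin{theorem}[Second stage]\label{th2}
Let $y_n$ be the solution of
\begin{equation}\label{ode}
\kappa_1\frac{d}{ds}\Theta_1(y)+p(y)\frac{dy}{ds}=\Gamma(y)\big(\Theta_2(y)-\Theta_1(y)\big)
\end{equation}
with $y_n(0)=X(t_n)$. Then, in probability,
\[
\lim_{n\to\infty}\ \sup_{t_n\le t\le\lambda n}|X(t)-y_n(t/n)|=0 .
\]
\end{theorem}

Proposition \ref{pr2} and Theorem \ref{th1} (i) will be proved in Section \ref{s6}, and the remaining claims in Section \ref{s8}.

\begin{remark}\label{rem}
(i) Theorem \ref{th1} (ii) says that at times much smaller than $n$ the piston behaves as an insulator: neither chamber loses entropy.

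(ii) Equation \eqref{ode} is the first law of thermodynamics for chamber 1. The function $\Theta_1$ is increasing and $\Theta_2-\Theta_1=p\,(\rho_1-y)/(\rho_1\rho_2)$. So $dy/ds$ equals $\rho_1-y$ times a positive continuous function of $y$. Solutions are therefore unique and monotone, and they converge exponentially to $\rho_1$, where the temperatures agree. In particular, a piston released at equal pressures moves towards the hotter gas, and its relaxation time is of exact order $n$.

(iii) The function $Z$ is the friction exerted by the gas on a piston oscillating with frequency $\xi$. The term $4j$ is the friction in an infinite gas, and the other term sums all recollisions. If that term is dropped then $M\Gamma$ equals the right hand side of \eqref{light}, which is the value predicted in \cite{GPL}.
\end{remark}

\section{Forward and backward martingales}\label{s3}

Let $\Peq$ be the law of the process started from the Gibbs density proportional to $\exp(-n\cE)\,\theta_1^{c_1n-1}\theta_2^{c_2n-1}$. Under this measure $X$ has a beta distribution and $\theta_i$ has a gamma distribution with mean 1. Given $X$, the particles are independent, uniform and Maxwellian at temperature 1. The flux of the Gibbs measure through a wall, conditioned on $\vartheta$, is \eqref{wall}. The usual flux argument for billiards then shows that, under $\Peq$, the process is a.s.\ defined for all times, stationary, and invariant under the reversal of time and velocities.

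On the set $\{\cE\le\cE_0+1\}$, whose probability tends to 1, our initial law has a density at most $\exp(C_0n)$ with respect to the Gibbs measure. So we may discard any event whose $\Peq$-probability is at most $\exp(-(C_0+1)n)$.

Let $T=\lceil\lambda n\rceil$. We observe the system on $[0,2T]$. Outside this interval we keep $X$ and $\theta_i$ constant and count no collisions. The interval $[k,k+1]$ will be called \emph{window $k$}. We will usually consider one chamber and drop its index, so that $X$ is its length and $V=dX/dt$. We write $\av g_t=\frac1n\sum g(u,w)$, with the sum over its particles at time $t$. Let $P(t)$ be the momentum given by this gas to the piston up to time $t$. By \eqref{coll},
\begin{equation}\label{newton}
M\,dV_1=dP_1-dP_2,\qquad dE_1=-\bar V\,dP_1 .
\end{equation}

A \emph{cycle} is the motion of a particle between two visits to the end wall. It starts at a time $a$ with data $(u,w)$, first hits the piston at a time $\tau$, and ends at a time $b$ with data $(u',w)$. The velocity $v$ decreases during a cycle. If there is one hit then $u'=u-2\bar V$. If there are more, then \eqref{coll} at the first and last hits gives $u+u'\le4\sup|V|$.

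For a function $H(t,u,w)$, define the following sums over the wall collisions, where $(u^-,w^-)$ are the data of the arriving particle:
\[
\Out(H)=\frac1n\sum H(a,u,w),\qquad \In(H)=\frac1n\sum H(a,u^-,w^-),
\]
\[
\Mean(H)=\frac1n\sum\Lambda^n_\vartheta H(a,\cdot),\qquad N=\Out-\Mean,\qquad B=\In-\Mean .
\]
Let $m=\frac1n\sum\delta_a$, and let $H_t$ be the translate $H(\cdot-t,u,w)$. The sum $N$ is a martingale. Under $\Peq$, the sum $B$ is a martingale in reversed time. The energy balance of the wall is
\begin{equation}\label{walleq}
c\int h\,d\theta=(\In-\Out)(he)=(B-N)(he).
\end{equation}
For $\vartheta$ in a compact subset of $(0,\infty)$, the densities of $\Lambda^n_\vartheta$ and $\Lambda_\vartheta$ differ by at most $Cn^{-1}u\exp(-e/C)$. This error is negligible everywhere below.

\begin{lemma}\label{static}
On events whose probabilities tend to 1, the following hold for all $t\le2T$.

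(i) $X,\theta\in[1/C,C]$ and $|V|\le C$.

(ii) All emitted energies are at most $\log^2n$, $\Out((1+e)^{16}\one_{[t,t+1]})\le C$, and
\begin{equation}\label{mass}
\frac1n\sum_{a\le t}(1+e)^{16}\,\one\Big\{u\le\min\Big(U,\frac3{t-a}\Big)\Big\}\le C\min(U,1),\qquad n^{-1/2}\le U\le\infty .
\end{equation}

(iii) Every weak limit of empirical measures, taken on these events at times in $n^{-1}\mathbb Z$, has a density $f$ with $\int f\log f\le C$.
\end{lemma}

\begin{proof}
The upper bounds in (i) follow from conservation of energy. For any $A$, the Gibbs probability that $X<2/C$ or $\theta<2/C$ is at most $\exp(-An)$ if $C$ is large. Since $X$ is Lipschitz, a union bound over a grid gives the bound on $X$. By the flux formula, the $\Peq$-expected number of collisions after which $\theta<1/C$ is at most $CnT\exp(-An)$. This proves (i).

Each emission has $u\le1$ with conditional probability at least $1/C$. Such a cycle lasts at least $1/C$, so a particle starts at most $C$ of them in a window. Hence a window contains at most $Cn$ emissions, up to an exponentially small probability. The bound on the energies follows from \eqref{wall}. The sum in \eqref{mass} has compensator at most $C\sum_{l\ge1}\min(U^2,l^{-2})$. Now (ii) follows from Bernstein's inequality for martingales and a union bound over windows and dyadic $U$.

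Let $\gamma$ be the product of Lebesgue measure on $[0,1]$ and the standard Maxwellian. For bounded continuous $\phi$, the Gibbs probability that $X\ge1/C$ and the average of $\phi$ over the particles exceeds $\log\int\exp(\phi)\,d\gamma+\log C+A$ is at most $\exp(-A\rho n)$. Take a union bound over the times and over the first $n$ functions of a countable dense family. The variational formula for entropy gives (iii).
\end{proof}

Let $Y_k(g)$ be the maximum of $|N(g\one_J)|+|B(g\one_J)|$ over intervals $J$ in window $k$. Let $Y_k(g,\delta)$ be the same maximum over intervals with $m(J)\le\delta$.

\begin{lemma}\label{mart}
Suppose that $|g(u,w)|\le1+e$ and that $\Lambda^n_\vartheta(g^2\exp(e/C))\le\sigma^2$ for all $\vartheta$ allowed by Lemma \ref{static}. Let $r\ge1$ and $0<\delta<1$. On the event of that lemma, outside an event of probability $\exp(-nr)$,
\[
\sum_{k<2T}\min\Big(\frac{Y_k(g)^2}{\sigma^2},Y_k(g)\Big)\le Cr,\qquad
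\sum_{k<2T}\min\Big(\frac{Y_k(g,\delta)^2}{\delta\sigma^2},Y_k(g,\delta)\Big)\le C(r+|\log\delta|).
\]
\end{lemma}

\begin{proof}
We work under $\Peq$ and count only the first $Cn$ collisions in each window, and only those with $\vartheta$ in the allowed range. Let $y_k$ be the part of $Y_k(g)$ due to $N$. By Bernstein's maximal inequality, given the past at time $k$, the probability that $y_k>x$ is at most $2\exp(-n\min(x^2/\sigma^2,x)/C)$. So $\exp(n\min(y_k^2/\sigma^2,y_k)/(2C))$ has bounded conditional expectation. There are $O(n)$ windows, so the product of these variables has expectation $\exp(O(n))$. Markov's inequality gives the bound for $N$ with $\Peq$-probability of failure at most $\frac12\exp(-(C_0+r)n)$. Time reversal gives it for $B$.

For the second estimate, split the collisions in a window into $C/\delta$ consecutive groups of $\delta n$. The tail bound becomes $C\delta^{-1}\exp(-n\min(x^2/(\delta\sigma^2),x)/C)$.
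\end{proof}

Fix a smooth nondecreasing $\chi$, equal to 0 on $[0,1]$ and to 1 on $[2,\infty)$. Let $\chi_U(u)=\chi(u/U)(1-\chi(uU))$. We apply Lemma \ref{mart} to $g=e$ with all dyadic $\delta$. We also apply it to the products of $1$ and $e$ with $1-\chi(u/U)$ and with $1-\chi_U$, for dyadic $U\in[n^{-1/2},1]$. For these products, $\sigma\le CU$.

A \emph{test function} is a sum $H_0(t,u)+wH_1(t,u)+h_0(t)+h_1(t)e$, where $H_0,H_1$ vanish for $u$ outside a compact subset of $(0,\infty)$. Let $[H]=\sum_{l\in\mathbb Z}(1+|l|)\|H\|_l$, where $\|H\|_l$ is the sum of the $C^3$ norms of the four coefficients in window $l$. For each such compact set there is a function $d$ with
\begin{equation}\label{unif}
|N(H_t)|+|B(H_t)|\le[H]\,d(t)\quad\text{for all $H$ and $t$},\qquad\int d(t)^2\,dt\le C .
\end{equation}
To see this, expand $H_0,H_1$ in Fourier series in $u$. The $r$-th coefficient has $C^1$ norm $O(r^{-2})$ in $t$. Since $Y_k\le C$, Lemma \ref{mart} bounds the $\ell^2$ norm of $(Y_k)$ for the $r$-th basis function by $C\sqrt r$. Sum over $r$ and take the Hardy--Littlewood maximal function. Note that $H$ in \eqref{unif} may depend on $t$ and on the outcome.

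Fix $\eps>0$. Let $\Omega_n$ be an event, with probability at least $1-\eps$ for large $n$, on which all these bounds hold. We also require that the initial empirical measures converge with their moments, and that $\sup_t|N(H_t)|\to0$ for continuous compactly supported $H$. The last property follows from Azuma's inequality.

We will later bound the expectations of a few more quantities defined on $[0,2T]$. These are computed for the process stopped when the relevant bounds of Lemma \ref{static} fail. We include in $\Omega_n$ the estimates which follow by Markov's inequality, with summable weights when there is a dyadic parameter.

From now on we argue along an arbitrary sequence of outcomes in $\Omega_n$. Constants may depend on $\eps$ and $\lambda$, and $o(1)$ refers to $n\to\infty$ with all other parameters fixed. The symbols $\eps_U,\eps_\delta,\eps_L$ denote numbers independent of $n$ which tend to 0 as $U\to0$, $\delta\to0$, $L\to\infty$.

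\section{Mechanical equilibrium}\label{s4}

Move the origin of time to an integer $s_n\le T$. We consider two cases: either $s_n=0$, or $s_n\to\infty$ and $\sup_{t\le s_n}\av{e^2}_t$ stays bounded in both chambers. A subsequential limit will be called an \emph{initial solution} in the first case and an \emph{eternal solution} in the second.

\begin{lemma}\label{limit}
Along a subsequence, $X,V,\theta$ converge locally uniformly, and $\Out$, $\In$ and the empirical measures converge weakly, with their energies. The limit of $m$ has a density $m(t)$. The limits of $\Out$ and $\In$ have densities
\[
f^+=m(t)\,\theta(t)^{-2}\exp(-e/\theta(t))\qquad\text{and}\qquad f^-
\]
with respect to $u\,du\,dw\,dt$. The gas has a density $f$ which is constant along the cycles of the billiard in $0<x<X(t)$ and has boundary values $f^\pm$. The entropy $S=c\log\theta-\int f\log f$ is bounded and
\begin{equation}\label{Hthm}
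\frac{dS}{dt}=\int\Big(f^-\log\frac{f^-}{f^+}-f^-+f^+\Big)u\,du\,dw\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
Consider a time interval of small length $\delta$. A particle which collides in it starts within distance $\delta(u+C)$ from the wall or the piston. A cycle which begins in the interval and reaches the piston in it has $u\ge1/(C\delta)$. By Lemma \ref{static} and the energy bound, at most $(\eps_\delta+o(1))n$ cycles are involved. A cycle transfers momentum at most $2u+C$, and the second moments of $e$ are locally bounded. Hence $V$, $\theta$ and the empirical measures are asymptotically equicontinuous. This gives the convergence.

The limiting $X$ is $C^1$. Free motion and reflection preserve the flux measures $u\,du\,dt$ on the wall and $|v-V|\,dv\,dt$ on the piston. Tangential hits have zero flux. The flux of particles with bounded speed in bounded time is finite, so hits a.e.\ do not accumulate. A trajectory which never returns to the wall has $v\to0$, and such trajectories form a null set because Lebesgue measure is preserved. The same holds in reversed time. Thus $\cT:(a,u)\mapsto(b,u')$ is defined a.e.\ and preserves $u\,du\,da$, and almost every cycle has finitely many hits, all transversal. Such a cycle is stable under uniformly small perturbations of $(X,V)$.

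Since $N\to0$, the limit of $\Out$ is $m(dt)\Lambda_{\theta(t)}$. A particle emitted at $a\in(t-1,t)$ with $u<1/C$ is at $x=u(t-a)$ at time $t$. So Lemma \ref{static} (iii) implies that $m$ has a density and that $m\log m$ is locally integrable. All limiting measures are now known not to charge exceptional trajectories, and the claim about $f$ follows from stability.

It follows that the derivative of $\int f\log f$ is $\int(f^+\log f^+-f^-\log f^-)u\,du\,dw$. The fluxes $f^\pm$ have the same mass $m(t)$, so \eqref{walleq} gives $\int(f^+-f^-)\log f^+\,u\,du\,dw=c\theta'/\theta$. This proves \eqref{Hthm}. Finally, $S$ is bounded below by Lemma \ref{static} and above by the energy bound.
\end{proof}

Gibbs' inequality says that
\begin{equation}\label{gibbs}
S_i\le\kappa_i\log E_i+\rho_i\log X_i+\text{const},
\end{equation}
with equality exactly when gas $i$ is uniform and Maxwellian at the temperature of its wall. Let stars refer to a mechanical equilibrium. By concavity of the logarithm, every state with energy $\cE_0$ satisfies
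\begin{equation}\label{avail}
\sum_i\theta_i^*(S_i-S_i^*)\le\sum_i\big(E_i-E_i^*+p^*(X_i-X_i^*)\big)=-MV^2/2 .
\end{equation}
The cases of equality show that a state with $S_i\ge S_i^*$ for both $i$ coincides with that equilibrium.

\begin{proposition}\label{eternal}
(i) Every eternal solution is a mechanical equilibrium, constant in time.

(ii) Every initial solution satisfies $\sup_t\int e^2f\le C$, and $E_i^{\kappa_i}X_i^{\rho_i}$ never falls below its initial value.
\end{proposition}

\begin{proof}
We start with (ii). Given $a$, the variable $w$ is exponential and independent of the duration of the cycle. A cycle with large $u$ lasts at most $3/u$. These facts give the moment bound. The second claim follows from \eqref{Hthm} and \eqref{gibbs}. We turn to (i).

\medskip\noindent{\it Step 1.}
Translate the solution to integer times $s_l\to-\infty$. By a diagonal argument, a subsequence of the translates converges to another eternal solution. Since $S$ is bounded, \eqref{Hthm} and Pinsker's inequality show that $f^-=f^+$ for this limit. So $\theta$ is constant, and
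\begin{equation}\label{inv}
m(a)\exp(-u^2/2\theta)=m(b)\exp(-u'^2/2\theta)\qquad\text{for a.e.\ }(a,u).
\end{equation}
We will show that the limit is a mechanical equilibrium.

A fast cycle changes $u$ by at most $C$ and lasts between $1/(Cu)$ and $C/u$. So the orbit of $(a,u)$ under $\cT^{\pm1}$ visits any given time interval if $u$ is large enough. By \eqref{inv}, the set $\{m>0\}$ has positive measure in every interval.

Suppose that $|V|\ge\delta$ on an open interval. Choose in it a compact set $A$ of positive measure on which $\log m$ is bounded. The image of $A\times[r,2r]$ under $\cT$ lies in the product of the $C/r$-neighborhood of $A$ and $[r-C,2r+C]$. Comparing measures, we see that for large $r$ a set of cycles of positive measure has $a,b\in A$ and $u\ge r$. For them, $|u^2-u'^2|\ge\delta r$, which contradicts \eqref{inv}. Hence $V=0$. Now $m(a)=m(a+2X/u)$ a.e., so $m$ is constant. The pressures are equal by \eqref{newton}.

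\medskip\noindent{\it Step 2.}
We return to the original solution. By Step 1, $V(t)\to0$ as $t\to-\infty$. The variation of $V$ on $[t,t+1]$ also tends to 0. Indeed, the cycles weighted by $\chi(u/\delta)$ exert the force
\[
\int_{a<t}m(a)\,\chi(u/\delta)\,\frac{2(u-V(t))^2}{t-a}\,\frac u{\theta(a)}\exp\Big(-\frac{u^2}{2\theta(a)}\Big)da,\qquad u=\frac{X(t)}{t-a}.
\]
Along convergent translates, this converges locally uniformly to a constant within $\eps_\delta$ of the common pressure. The rest of $dP$ is a positive measure with mass at most $C\delta$ per window.

Fix a very negative $a$. Parametrize some of the cycles starting at $a$ by $\tau\in[a+1,a+2]$. Then $u=X(\tau)/(\tau-a)$ and $b=\tau+X(\tau)/(u-2V(\tau))$. The continuous function $b-(2\tau-a)$ of $\tau$ is small both uniformly and in variation. By Banach's indicatrix formula, the image of $|db|$ under $b$ dominates Lebesgue measure on the range of $b$, and its total mass is close to 2. So the image of $d\tau$ is close in total variation to the uniform distribution on $[a+2,a+4]$, with an error tending to 0 as $a\to-\infty$.

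\medskip\noindent{\it Step 3.}
Write the time integral of \eqref{Hthm} as an integral over cycles, using $f^-(b,u',w)=f^+(a,u,w)$. Keep only the cycles of Step 2 with $w\le1$. For these, $f^-/f^+$ is asymptotic to $m(a)/m(b)$.

Since $m$ has bounded integrals over windows, Step 2 shows that $m(b)\le C$ for at least half of the values of $\tau$. Hence, if $m(a)$ exceeds a large constant $C_1$, these cycles contribute at least $m(a)\log m(a)/C$. It follows that
\begin{equation}\label{spike}
\lim_{s\to-\infty}\int_{-\infty}^s\one_{\{m>C_1\}}\,m\log m\,da=0 .
\end{equation}
The integrand in \eqref{Hthm} is also at least $(\sqrt{f^-}-\sqrt{f^+})^2$. By Step 2 again, along the translates, $\sqrt{m(a)}-\sqrt{m(b)}\to0$ locally in measure on the strip $2<b-a<4$. Together with \eqref{spike}, this shows that $m(s_l+\cdot)$ converges to its constant weak limit in $L^1_{\rm loc}$.

Therefore $f(s_l)$ converges to the equilibrium density in $L^1$. Since $f\le Cm(a)$ along a cycle, \eqref{spike} gives convergence of the integral of $f\log^+f$. Fatou's lemma applies to the negative part. Thus $\lim_lS_i(s_l)\ge S_i^*$, where stars refer to the limit in Step 1. By \eqref{Hthm}, $S_i(t)\ge S_i^*$ for all $t$ and both $i$. Now \eqref{avail} completes the proof.
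\end{proof}

\section{Force on the piston}\label{s5}

By Proposition \ref{eternal} (ii), we can choose integers $T_0\le t_n$ which tend to infinity so slowly that, on $\Omega_n$,
\begin{equation}\label{start}
\sup_{t\le T_0}\av{e^2}_t\le C,\qquad E_i(T_0)^{\kappa_i}X_i(T_0)^{\rho_i}\ge E_i(0)^{\kappa_i}X_i(0)^{\rho_i}-o(1).
\end{equation}
Fix a large $R$. Let $T_1$ be the smaller of $T$ and the first integer after $T_0$ at which $\av{e^2}>R$ in either chamber. Put $I=[T_0,T_1]$. The terms $o(1)$ below may depend on $R$, but the constants will not.

By Proposition \ref{eternal} (i), uniformly in $t\in I$, the system is asymptotic to a mechanical equilibrium on every bounded neighborhood of $t$. We call this fact \emph{local equilibrium}. The quantities estimated below are bounded and vanish in equilibrium. So when one of them is convolved with a fixed rapidly decreasing kernel, its values outside $I$ change the $L^1(I)$ and $L^2(I)$ norms by $o(1)$. We will use this without further mention.

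We write $\|\cdot\|$ for the norm in $L^2(I)$ and identify sequences indexed by windows with step functions. Let
\[
v_k=\sup_{k-1\le t\le k+2}|V(t)|,\qquad\nu=1+\|v\| .
\]
Our first goal is to prove that $\nu\le C$.

Fix a smooth probability density $\phi^0$ supported in $[0,1]$. Let $j(t)=m(\phi^0_t)$, $z=(X,\theta,j)$ and $\bar p=j\sqrt{2\pi\theta}$. For $t$ in window $k$, define
\[
\zs(t)=\zs_k=n^{-1/2}+v_k+\sup\frac{|X(r)-X(s)|+|\theta(r)-\theta(s)|+|m(\phi_r)-j(s)\int\phi|}{1+|r-s|}.
\]
The supremum is over $s$ in window $k$, all $r$, and all $\phi$ supported in $[0,2]$ with $C^3$ norm at most 1. Chords of the graph of $X$ with one end in window $k$ have slopes at most $2\zs_k$ in absolute value.

In a formula at time $t$, the parameters $X,\theta,j$ are taken at time $t$ unless indicated otherwise. Let $DH(s,u,w)=H(s+X/u,u,w)$. This operator has the symbol $D$ from \eqref{imp}. For a function $\Psi(\alpha,X,\theta)$, define $[\Psi]$ like $[H]$, using three derivatives in $\alpha$ and one in $(X,\theta)$.

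\begin{lemma}\label{slow}
We have $\|\zs\|\le C\nu$, and $\zs=o(1)$ within any bounded distance from $I$. Moreover,
\begin{equation}\label{comp}
\Big|\frac1n\sum\Psi(t-a,X(a),\vartheta)-j\int\Psi(\alpha,X,\theta)\,d\alpha\Big|\le C[\Psi]\,\zs(t).
\end{equation}
\end{lemma}

\begin{proof}
The second claim follows from local equilibrium, and \eqref{comp} follows from the definition of $\zs$ and a partition of unity.

By \eqref{walleq} and Lemma \ref{mart}, the oscillations of $\theta$ on windows have norm at most $C$. Those of $X$ have norm at most $\nu$. Suppose that $\phi$ is as in the definition of $\zs$ and $\int\phi=0$. Define $H(s,u)$ by
\[
H(s,u)\,\Lambda_\theta(du)=\phi(s-\ell)\,\phi^0(s-3)\,d\ell,\qquad\ell=2X/u .
\]
Then $\Lambda_\theta H(s,\cdot)=0$ and $\Lambda_\theta D^2H(s,\cdot)=\phi(s)$. By \eqref{unif}, $m(\phi_t)$ equals $\Out((D^2H)_t)-\In(H_t)$, up to an error with norm at most $C$, uniformly in $\phi$. This difference involves at most $Cn$ cycles, with $u$ in a compact subset of $(0,\infty)$. By local equilibrium, each has one hit. So $(b,u')$ differs from $(a+2X/u,u)$ by at most $C$ times the supremum of $|V|$ near $t$. Hence the supremum of $|m(\phi_t)|$ over such $\phi$ has norm at most $C\nu$.

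The numerator in the definition of $\zs$ is at most a constant times the sum of these local quantities over the windows between $s$ and $r$. The windows in $I$ are handled by the Hardy--Littlewood inequality. The others contribute at most $\min(o(1),C/(1+\operatorname{dist}(t,\partial I)))$, which has norm $o(1)$.
\end{proof}

We will now use the randomness of the directions. Call a cycle \emph{pending} between the times $a$ and $\tau$. Let $\cG_t$ contain the history of both chambers up to time $t$, except that only $a$ and $e$ are known for pending cycles. The direction of a pending particle has had no effect on the rest of the system. Its first hit occurs when the continuous nonincreasing function
\[
\bar u(t)=\min_{a<r\le t}X(r)/(r-a)
\]
reaches $u$. Since $u^2/2$ is uniform on $[0,e]$, the $\cG_t$-intensity of the first hit is
\begin{equation}\label{rate}
\frac2X\,(\bar u-V)_+\,\one\{\bar u=X/(t-a),\ \bar u^2<2e\}.
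\end{equation}
By \eqref{mass}, the sum of $(1+e)^{16}$ over the pending cycles with $\bar u\le U$ is at most $Cn\min(U,1)$ for $U\ge n^{-1/2}$.

Fix a dyadic $U\in[n^{-1/2},1]$. Sum $(1+e)^2$ over the first hits in window $k$ with $u\le U$ and $|V(\tau-)|\le U$. The compensator is at most $CnU^2$. By Rosenthal's inequality, the martingale part $\Delta_U$ has $L^8$ norm at most $C(nU^2)^{1/2}$. We have $\Delta_U\le nU^2+\Delta_U^4/(nU^2)^3$. The variable $\zeta_k=n^{-1}\sum_U\Delta_U^4/(nU^2)^3$ has second moment at most $C/n^2$. So $\sum\zeta_k\le C$ and $\max\zeta_k=o(1)$ on $\Omega_n$. Put $U_k=10\zs_k+\sqrt{\zeta_k}$. Then the sequence $(U_k)$ has norm at most $C\nu$, it is $o(1)$ near $I$, and
\begin{equation}\label{count}
\frac1n\sum(1+e)^2\,\one\{k\le\tau<k+1,\ u\le U\}\le C\min(U,1)^2\qquad\text{for all }U\ge U_k .
\end{equation}

A cycle is \emph{regular} if it starts after time 0, its first hit is in some window $k<2T$, and $u\ge U_k$. After this hit the particle is too fast to be caught by the piston. So a regular cycle has exactly one hit, satisfies $|u'-u|\le u/5$, and lasts at most $3/u$. All other cycles are \emph{irregular}.

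\begin{lemma}\label{irr}
Uniformly in $t\in I$, the particles in irregular cycles have axial speeds $o(1)$ and total mass $o(1)$. The sum of $(1+w)^2/n$ over the irregular cycles which meet $I$ is at most $C\nu^2$. Also, $\av{e^2}_t\le C\nu^2$ on $I$.
\end{lemma}

\begin{proof}
Fix $\delta>0$. For large $n$, a particle with axial speed at least $\delta$ at a time in $I$ is in a regular cycle, because $V$ and $U_k$ are $o(1)$ near $I$. This and local equilibrium give the first claim. An irregular cycle which meets $I$ is in progress at $T_0$, or has its first hit in $I$, or is pending at $T_1$. The three classes are bounded by \eqref{start}, \eqref{count} and \eqref{mass}. Regular cycles contribute at most $C$ to $\av{e^2}_t$, by \eqref{mass}.
\end{proof}

Let $\omega_k(\delta)$ be the supremum of $|V(t)-V(s)|+|\theta(t)-\theta(s)|$ over $t$ in window $k$ and $|s-t|\le\delta$.

\begin{lemma}\label{force}
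(i) We have
\begin{equation}\label{dec}
dP=\bar p\,dt+\beta\,dt+d\cM+dP^*,
\end{equation}
where $\|\beta\|\le C\nu$ and $\cM$ is a $\cG_t$-martingale whose bracket has density at most $C/n$. The measure $P^*$ is positive, $P^*(I)=o(\nu^2)$, and its masses on windows have norm $o(\nu)$.

(ii) Multiply the momentum transferred at each first hit by $1-\chi_U(u)$. Then (i) holds with $\bar p$ replaced by $j\Lambda_\theta(2u(1-\chi_U))$, with $\|\beta\|\le(\eps_U+o(1))\nu$, and with bracket density at most $\eps_U/n$.

(iii) We have $\|\bar p_1-\bar p_2\|\le C\nu$ and $\|\omega(\delta)\|\le(\eps_\delta+o(1))\nu$.
\end{lemma}

\begin{proof}
Let $\cM$ be the compensated sum of the momenta transferred at the first hits of cycles started after time 0. Let $P^*$ account for all other hits. These belong to irregular cycles, along which $v$ is monotone and $o(1)$ during $I$. By Lemma \ref{irr}, $P^*(I)=o(\nu^2)$ and each window has mass $o(1)$. This gives the claims about $P^*$. The bound on the bracket follows from \eqref{rate} and \eqref{mass}.

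Let $\alpha=t-a$. If $X/\alpha>2\zs(t)$ then $\bar u=X/\alpha$, and the cycle is pending exactly when $u<X/\alpha$. By \eqref{rate} and \eqref{mass}, the compensator has density $(4/X)\Sigma(t,X)+O(\zs)$, where
\[
\Sigma(t,x)=\frac1n\sum_{a<t}(x/\alpha)^2\,\one\{u<x/\alpha<\sqrt{2e}\}.
\]
Replace each term by its conditional expectation just before the emission. For $\vartheta=\theta$ this is $(x^4/2\theta\alpha^4)\exp(-x^2/2\theta\alpha^2)$. By \eqref{comp}, the resulting expression for the density is $j\Lambda_\theta(2u)+O(\zs)=\bar p+O(\zs)$.

The error made in this replacement must be bounded uniformly in $x\in[1/C,1]$. Write the increment in $x$ of each term as the difference of its positive and negative variations. The first, second and fourth conditional moments of the variation on $[x,x']$, summed over cycles, are at most $Cn|x-x'|$. By Rosenthal's inequality, the increments of the centered sums have fourth moments at most $C|x-x'|^2/n^2$ when $|x-x'|\ge n^{-1/2}$. Apply chaining on the dyadic grid of mesh about $n^{-1/2}$, and monotonicity between the grid points. The supremum of the error has second moment at most $C/n$. Integrating over $t$, we get norm at most $C$. This proves (i).

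For (ii), the terms acquire the factor $1-\chi_U(x/\alpha)$, which vanishes unless $\alpha\le CU$ or $\alpha\ge1/(CU)$. Each bound above then gains a positive power of $U$. The only exception is the error $O((\zs)^2)$, whose norm is $o(\nu)$.

The increments of $\cM$ on windows have norm at most $C$. Integrating \eqref{newton} over $[t,t+1]$ and using (i) gives the first bound in (iii). By the Burkholder inequality with exponent 4, applied on $C/\delta$ intervals, the modulus of continuity of $\cM$ at scale $\delta$ in a window has second moment at most $C\sqrt\delta/n$ for large $n$. The drift of $V$ has norm at most $C\nu$, so it contributes $C\sqrt\delta\,\nu$. This proves the bound for $V$.

By local equilibrium, intervals of length $\delta$ near $I$ have $m$-measure at most $C\delta$, and $Y_k(e)=o(1)$ there. So Lemma \ref{mart} gives $\|Y(e,C\delta)\|^2\le C(\delta+o(1))(1+|\log\delta|)$. The bound for $\theta$ follows from \eqref{walleq}.
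\end{proof}

\section{Linear response}\label{s6}

We write $V(h)=\int hV\,dt$ and $P(h)=\int h\,dP$. Errors in this section are measured in the norm $\|\cdot\|$, as functions of $t$. Test functions may depend continuously on the parameters $z(t)$ of both chambers.

\begin{lemma}\label{lin}
Let $H=H_0+wH_1$ and $h$ be smooth and compactly supported in time. Then, for fixed $U$,
\begin{align}
\In(H_t)&=\Out((D^2H)_t)-\frac{2j}\theta\,V\big(\Lambda_\theta(uDH)_t\big)+o(\nu),\label{lin1}\\
\frac1n\sum\chi_U(u)\,2(u-\bar V)\,h(\tau-t)&=\Out((2u\chi_UDh)_t)-4j\Lambda_\theta(\chi_U)V(h_t)+o(\nu).\label{lin2}
\end{align}
\end{lemma}

\begin{proof}
All cycles involved are regular. Put $x(\tau)=X(\tau)-X(t)$ and $G=DH$. Up to quadratic terms in the nearby values of $v_k$,
\[
b=a+\frac{2X}u+\frac{2x(\tau)}u+\frac{2X\bar V}{u^2},\qquad u'=u-2\bar V .
\]
Quadratic terms have norm $o(\nu)$. So Taylor's formula gives
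\[
\In(H_t)-\Out((D^2H)_t)=\frac1n\sum\Big(\frac{2x(\tau)}u\,\partial_sG-2\bar V\,\partial_uG\Big)(\tau-t,u,w)+o(\nu).
\]
By local equilibrium, the empirical measure of $(\tau-t,u,w)$ is asymptotic to $j\,ds\,\Lambda_\theta$. The function $V$ is within $C\omega(\delta)$ of a function with Lipschitz constant $Cv/\delta$. Hence replacing the sum by the integral produces an error of norm at most $C\|\omega(\delta)\|+o(\nu)$, for every $\delta$. By Lemma \ref{force} (iii), this is $o(\nu)$.

Integration by parts in $s$ turns the integrand into $-2V(G/u+\partial_uG)$. Integration by parts in $u$ gives $\Lambda_\theta(G/u+\partial_uG)=\Lambda_\theta(uG)/\theta$. This proves \eqref{lin1}. The proof of \eqref{lin2} is the same. There $\tau=a+X/u+x(\tau)/u$, and the first order term is $2\chi_U(xh'-\bar Vh)$.
\end{proof}

\begin{proposition}\label{apriori}
For large $n$, we have $\nu\le C$. If $R$ is large enough then $T_1=T$.
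\end{proposition}

\begin{proof}
Choose $\phi\in C_c^\infty(0,\infty)$ with $\int\phi(\alpha)\alpha^{-1}d\alpha=0$ and $\int\phi''(\alpha)\alpha^{-1}d\alpha=1$. Given $h\in C_c^\infty(\R)$, define $H$ by
\[
DH(s,u)\,\Lambda_\theta(du)=\big(h(s)\phi''(\alpha)-h''(s)\phi(\alpha)\big)\,d\alpha,\qquad\alpha=X/u .
\]
Two integrations by parts in $\alpha$ show that $\Lambda_\theta H(s,\cdot)=\Lambda_\theta D^2H(s,\cdot)=0$ for every $s$. On the other hand, $\Lambda_\theta(uDH)=Xh$. By \eqref{unif} and the bound on the oscillations of $\theta$, both $\In(H_t)$ and $\Out((D^2H)_t)$ have norms at most $C_h$. So \eqref{lin1} yields $\|V(h_t)\|\le C_h+o(\nu)$.

Let $h$ be a probability density supported in $[0,\delta]$. Then
\[
\|v\|\le C\delta^{-1/2}\|V(h_t)\|+C\|\omega(\delta)\|+o(1)\le C_\delta+(\eps_\delta+o(1))\nu .
\]
For small $\delta$, this gives $\nu\le C$, with $C$ independent of $R$. By Lemma \ref{irr}, $\av{e^2}_{T_1}$ is bounded by a constant independent of $R$. We take $R$ larger than that constant.
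\end{proof}

\begin{proof}[Proof of Theorem \ref{th1} (i)]
Local equilibrium holds on $I=[T_0,T]$ for outcomes in $\Omega_n$, and $\eps$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr2}]
Let $\xi\ne0$, and let $|\cdot|_2$ be the norm in $L^2(\Lambda_\theta)$. If $D^2WH=H$ then $|WH|_2=|H|_2$, so $H$ is constant. Since $D^2$ is not identically 1, $H=0$. So $F$ is well defined. The substitution $u\mapsto|\xi|Xu$ shows that the two coefficients of $WF$, and $Z$, are smooth in $\xi\neq0$ and in the parameters.

We have $F=D(2u+DWF)$ and $\Lambda_\theta(u^2)=2\theta$. Hence $|F|_2^2=8\theta+4\Re\Lambda_\theta(uDWF)+|WF|_2^2$. Each eigenvalue $\gamma$ of the normal operator $W$ satisfies $|\gamma|^2+|1-\gamma|^2=1$. We obtain the fluctuation--dissipation relation
\begin{equation}\label{fdt}
j\,|(1-W)F|_2^2=2\theta\Re Z .
\end{equation}
If this vanished, $F$ would be a constant with $F(1-D^2)=2uD$, which is impossible. So $\Re Z>0$.

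The integrand in \eqref{cond} is therefore positive and at most $1/4$. By the Riemann--Lebesgue lemma, $Z\to4j$ as $|\xi|\to\infty$, locally uniformly in the parameters. So the integrand is $O(\xi^{-2})$, and $\Gamma$ is finite and continuous. After the substitution $\xi\mapsto\xi/M$, dominated convergence gives $M\Gamma\to4j_1j_2/(j_1+j_2)$. This is \eqref{light}.
\end{proof}

We let functions of $\xi$ act as Fourier multipliers in time, with $d/ds$ corresponding to $\mathrm i\xi$.

\begin{proposition}\label{resp}
Suppose that the Fourier transform of $h$ is smooth, with compact support in $\R\setminus\{0\}$. Let $\mathcal N(h)=N\big(((1-W)\chi_UFh)_t\big)$. Then
\[
\big\|P(h_t)-\mathcal N(h)+V((Zh)_t)\big\|\le\eps_U+o(1).
\]
\end{proposition}

\begin{proof}
We omit the subscript $t$ and write $\approx$ for equality up to an error of norm $\eps_U+o(1)$. All test functions in this proof have integral zero in time, for each $(u,w)$. For such functions, \eqref{unif} and \eqref{comp} bound $\In(H)$ and $\Out(H)$ by $C[H](d+\zs)$. Also $|V(h)|\le C[h]\zs$, and Lemma \ref{force} gives a similar bound for sums over hits. So Lemma \ref{lin} extends to these functions by density.

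First we linearize the wall. Expand $\Lambda_\vartheta$ around $\theta=\theta(t)$ and replace the sum by an integral as in Lemma \ref{lin}. This gives
\[
\Mean(H)=m(\Lambda_\theta H)+\frac j{\theta^2}\int\big(\theta(t+s)-\theta\big)\Lambda_\theta(\eta H)(s)\,ds+o(1).
\]
If $H$ is orthogonal to $1$ and $\eta$ then $\Out(H)=N(H)+o(1)$. If $H$ depends only on time then $\Out(H)=\In(H)$. Finally, $\Lambda_\theta(\eta^2)=2\theta^2$, so \eqref{walleq} gives
\[
\Out(\phi'\eta)=N(\phi'\eta)-(2j/c)(\In-\Out)(\phi\eta)+o(1).
\]
Any function of time with finite norm $[\,\cdot\,]$ can be written as $(2j/c)\phi-\phi'$. So the three cases combine into
\begin{equation}\label{lin3}
\Out(H)=\In(WH)+N((1-W)H)+o(1).
\end{equation}

Next we remove the cutoffs. Let $G=WFh$, which has the form $h_0+h_1e$. For $g=1$ or $e$, local equilibrium gives $Y_k((1-\chi_U)g)=o(1)$ near $I$. By Lemma \ref{mart}, this sequence has norm at most $CU+o(1)$. Together with \eqref{comp}, this shows that $\In((1-\chi_U)G)\approx0$. By \eqref{lin1},
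\[
\In(G)\approx\Out(\chi_UD^2G)-(2j/\theta)\,V(\Lambda_\theta(uDG)).
\]
A shift by $X/u$ multiplies $[\,\cdot\,]$ by at most $C(1+1/u)$, which is $\Lambda_\theta$-integrable. Hence $[W(1-\chi_U)Fh]\le\eps_U$, and \eqref{lin3} gives
\[
\Out(\chi_UFh)\approx\In(G)+\mathcal N(h).
\]
By \eqref{lin2} and Lemma \ref{force} (ii),
\[
P(h)\approx\Out(2u\chi_UDh)-4jV(h).
\]
Since $2uDh=Fh-D^2G$, the last three formulas prove the proposition.
\end{proof}

\section{Heat flux}\label{s7}

Fix an even Schwartz function $K$ whose Fourier transform is 1 on $[-1,1]$, lies in $[0,1]$, and vanishes outside $[-2,2]$. Let $K_L=L^{-1}K(\cdot/L)$ and $k_L=K_L*K_L$. In this section $V$, $X$ and $P$ refer to chamber 1. The energy which this chamber receives at frequencies above $1/L$ is
\[
q(t)=-\int_{T_0}^t(\bar V-k_L*V)\,dP .
\]
From now on we may discard further events of vanishing probability.

\begin{proposition}\label{heat}
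Uniformly in $t\in I$,
\[
\Big|q(t)-\frac1n\int_{T_0}^t\Gamma(X)\big(\Theta_2(X)-\Theta_1(X)\big)\,ds\Big|\le\eps_L+o(1).
\]
\end{proposition}

\begin{proof}
{\it Step 1.} Let $J=(T_0,t]$. We will show that
\begin{equation}\label{high}
\Big|\int_J(k_\delta*V-\bar V)\,dP\Big|\le\eps_\delta+o(1).
\end{equation}
We use \eqref{dec}. The measure $P^*$ contributes $o(1)$. By Lemma \ref{force} (iii), $\|k_\delta*V-V\|\le\eps_\delta+o(1)$. This takes care of $\beta$ and of $\bar p-K*\bar p=O(\zs)$. For $K*\bar p$, integrate by parts and use $|k_\delta*X-X|\le C\delta\zs$ and $|(K*\bar p)'|\le C\zs$.

It remains to treat $d\cM$. Let $\phi(s)=\int_s^\infty k_\delta$. Since $k_\delta$ is even and $\bar V$ is the midpoint of the jump,
\[
k_\delta*V(r)-\bar V(r)=\int_{s>r}\phi(s-r)\,dV(s)-\int_{s<r}\phi(r-s)\,dV(s).
\]
Define the predictable processes $\Phi^V(r)=\int_{s<r}\phi(r-s)\,dV(s)$ and $\Phi^{\cM}(r)=\int_{s<r}\phi(r-s)\,d\cM(s)$. By Fubini's theorem,
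\[
\int_J(k_\delta*V-\bar V)\,d\cM=\int_J\Phi^{\cM}\,dV-\int_J\Phi^V\,d\cM+o(1).
\]
The error comes from pairs $r,s$ separated by an endpoint of $J$. It is $o(1)$ after an integration by parts in $s$, because $V=o(1)$ near $I$ and $\cM$ has bounded variation per window.

Both $\Phi^V$ and $\Phi^{\cM}$ are uniformly $o(1)$ on $I$. For $\Phi^{\cM}$ this holds because the maximal increments of $\cM$ on windows have fourth moments $O(n^{-2})$. So the integrals of these processes against $\cM_1$ and $\cM_2$ have brackets $o(T/n)$, and they tend to 0 uniformly, in probability. By \eqref{newton} and Lemma \ref{force}, the rest of $dV$ consists of a measure of mass $o(1)$ and a drift of norm at most $C$. The expectation of $\|\Phi^{\cM}\|^2$ is at most $C\delta$. This proves \eqref{high}.

\medskip\noindent{\it Step 2.} Let $\psi=k_\delta-k_L$. Choose an even $h$ as in Proposition \ref{resp}, with $\hat h=1$ on the support of $\hat\psi$. Then
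\begin{equation}\label{band}
\int_J(\psi*V)\,dP=\int_JV(\psi_s)\,P(h_s)\,ds+o(1).
\end{equation}
Let $\mu=(Z_1+Z_2-\mathrm iM\xi)^{-1}$. Integrate \eqref{newton} against $\mu\psi$ and $\mu Z_1h$, and apply Proposition \ref{resp} to both chambers. Up to errors of norm $\eps_U+o(1)$,
\begin{equation}\label{solve}
V(\psi_s)=\mathcal N_1(\mu\psi)-\mathcal N_2(\mu\psi),\qquad
P(h_s)=\mathcal N_1((1-\mu Z_1)h)+\mathcal N_2(\mu Z_1h).
\end{equation}

We need a law of large numbers for products of these martingales. First let $H,H'$ be deterministic test functions, compactly supported in time. Subtract from $N(H_s)N(H'_s)$ the predictable bracket of the two sums and multiply by $n$. The resulting variables have bounded second moments and are orthogonal for distant values of $s$. So their averages over blocks of length $\ell$ have expected absolute values $O(\ell^{-1/2})$. By local equilibrium, the bracket is $n^{-1}(j\int\operatorname{Cov}_{\Lambda_\theta}(H,H')\,ds+o(1))$. For sums from different chambers, it is zero.

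The test functions in \eqref{solve} depend continuously on $z_1(s),z_2(s)$ in the norm $[\,\cdot\,]$, and these parameters vary by $o(1)$ on each block. By \eqref{unif}, at an arbitrarily small cost we may replace the test functions, on each block, by members of a finite deterministic family of compactly supported ones. There are $O(n/\ell)$ blocks. Letting $\ell\to\infty$ after $n\to\infty$, we see that the products in \eqref{band} may be replaced by their brackets, uniformly in $J$.

By Plancherel's theorem and \eqref{fdt}, as $U\to0$, $n$ times the bracket of $\mathcal N_i(g)$ and $\mathcal N_i(g')$ tends to $\pi^{-1}\theta_i\int\Re Z_i\,\hat g\,\overline{\hat g'}\,d\xi$. Note that $1-\mu Z_1=\mu(Z_2-\mathrm iM\xi)$. Therefore \eqref{band} equals
\[
\frac1n\int_J\frac{\theta_1-\theta_2}\pi\int_\R\hat\psi\,|\mu|^2\,\Re Z_1\,\Re Z_2\,d\xi\,ds+o(1).
\]
By local equilibrium, the parameters may be replaced with those of the mechanical equilibrium at $X(s)$. We combine this with \eqref{high} and let $\delta\to0$. The frequencies $|\xi|\le2/L$ contribute at most $C/L$ to \eqref{cond}.
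\end{proof}

\section{Slow drift}\label{s8}

It remains to show that the work done at low frequencies is $p\,dX$. This is delicate because slow particles make the gas lag behind its equation of state on all time scales. We will decompose the lag according to speed.

For a function $G(u,w)$, let $\av G^{\rm eq}=2jX\Lambda_\theta(G/u)$. This is the value of $\av G$ in a stationary gas with parameters $z(t)$. Fix $g=1$ or $g=e$, and let $A=A(g)=\av g-\av g^{\rm eq}$. For dyadic $U\in[n^{-1/2},1]$, put $G_U=g\chi(u/U)$ and
\[
A^{>U}=\av{G_U\one_{\rm reg}}-\av{G_U}^{\rm eq},\qquad A^{<U}=A-A^{>U},
\]
where $\one_{\rm reg}$ selects the particles in regular cycles. Let $A_U=A^{>U}-A^{>2U}$, with $A^{>2}=0$.

\begin{lemma}\label{dyad}
(i) We have $|A_U|\le CU$, $\sum_U\sup_I|A_U|=o(1)$ and $\sup_I|A|=o(1)$.

(ii) We have $\|K*A_U\|\le CU^{-1/2}$.

(iii) The derivative of $K*A^{<U}$ is the sum of a function with $L^2(I)$ norm at most $CU$ and a function with $L^1(I)$ norm at most $C$.
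\end{lemma}

\begin{proof}
The first bound follows from \eqref{mass}. By local equilibrium, $A$ and each fixed $A_U$ are $o(1)$ on $I$. This proves (i).

For (ii), let $G=G_U-G_{2U}$, with $G_2=0$. By (i), we may ignore times within $C/U$ of the ends of $I$. We compare $\av{G\one_{\rm reg}}_t$ with
\[
\Sigma(t)=\frac1n\sum G(u,w)\,\one\{a\le t<a+2X(a)/u\}.
\]
Consider a relevant regular cycle with its hit in window $k$. Its end differs from $a+2X(a)/u$ by at most $C\zs_k/U^2$. The hit changes $G$ by at most $C(1+e)\zs_k/U$, and the cycle lasts at most $C/U$. By \eqref{count}, all such cycles together contribute to the difference a function with $L^1$ norm at most $C\zs_k$, supported within $C/U$ of $k$. These supports overlap at most $C/U$ times. So, after convolution with $K$, the total has norm at most $CU^{-1/2}$.

The irregular cycles contribute to $\Sigma$ a bounded function with $L^1(I)$ norm at most $C/U$, by \eqref{mass} and Lemma \ref{irr}. Its norm is at most $CU^{-1/2}$.

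The martingale part of $\Sigma(t)$ has second moment at most $CU/n$, so its norm is at most $C$. The compensator is a sum as in \eqref{comp}, with $\Psi=\Lambda_\theta(G\one\{0\le\alpha<2X/u\})$. This function and its derivatives in $X$ and $\theta$ are $O(U^2)$ and vanish for $\alpha>C/U$. So $[K*\Psi]\le C$. Since $j\int\Psi\,d\alpha=\av G^{\rm eq}$, (ii) follows from \eqref{comp}.

For (iii), it suffices to bound the oscillations of $A^{<U}=\av{g-G_U\one_{\rm reg}}-\av{g-G_U}^{\rm eq}$ on windows. The second term contributes $CU\zs_k$. A regular hit changes the first term only if $u\le3U$, and then by at most $C(1+e)v_k/(nU)$. By \eqref{count}, these hits contribute $CUv_k$. Wall collisions contribute $Y_k(g-G_U)$, apart from corrections due to irregular cycles. These corrections and the irregular hits have a bounded sum over $I$, by Lemma \ref{irr}. Finally, apply Lemma \ref{mart} with $\sigma=CU$. The terms with $Y_k\le U^2$ have $\ell^2$ norm at most $CU$, and the others have a bounded sum.
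\end{proof}

\begin{proof}[Proof of Theorems \ref{th2} and \ref{th1} (ii)]
Fix $L\ge2$, so that $K_L=K_L*K$. Let $\tilde E=K_L*E_1$, $\tilde X_i=K_L*X_i$ and $\tilde p=K_L*dP_1$.

\medskip\noindent{\it Step 1.} Define $\tilde q$ by $\tilde q(T_0)=0$ and
\begin{equation}\label{first}
\tilde q'=\tilde E'+\tilde p\,\tilde X_1' .
\end{equation}
By \eqref{newton} and local equilibrium, $\tilde q=q+o(1)$ uniformly on $I$. We also have
\[
\tilde q'(t)=-\int K_L(t-s)\,\bar V(s)\,\big(dP_1(s)-\tilde p(t)\,ds\big).
\]
Insert \eqref{dec}. The absolutely continuous terms are bounded in $L^1(I)$ by the Cauchy--Schwarz inequality, and $P^*$ contributes $o(1)$. Replacing $\bar V$ by $V(s-)$ costs at most a constant times the sum of the squared jumps of $\cM$, whose expectation is $O(T/n)$. Stop the integral of $V(s-)\,d\cM$ when $\int_{T_0}^sV^2$ exceeds the bound of Proposition \ref{apriori}. Its convolution with $K_L$ has expected squared norm $O(1/n)$, and so bounded expected $L^1(I)$ norm. Thus $\int_I|\tilde q'|\le C_L$.

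\medskip\noindent{\it Step 2.} In each chamber, $\av1^{\rm eq}=X\bar p/\theta$ and $\av e^{\rm eq}=\frac32\theta\av1^{\rm eq}$. Hence
\begin{equation}\label{state}
X_i\bar p_i=\Xi_i\big(\rho_i-A(1),\,E_i-A(e)\big),\qquad\text{where}\quad\Xi_i(r,E)=\frac{rE}{c_i+3r/2}.
\end{equation}
We form a vector $\bA(t)\in\R^7$. One component is $K_L*(MV^2/2)$. For each chamber there are three more: $K_L*A(1)$, $K_L*A(e)$, and
\[
\tilde X_i\,\tilde p-\Xi_i\big(\rho_i-K_L*A(1),\,K_L*(E_i-A(e))\big).
\]
By \eqref{state} and Taylor's formula, the last expression is $\tilde X_i(\tilde p-K_L*\bar p_i)$ plus an error which, with its derivative, is at most $C_L(\zs)^2$. By Lemma \ref{force}, this component has norm at most $C$ and its derivative has norm at most $C/L$, for large $n$. The same holds for $K_L*(MV^2/2)$. These components are uniformly $o(1)$ on $I$.

Since $\tilde X_1+\tilde X_2=1$ and $\cE$ is conserved, $\tilde p$ and $\tilde X_1$ are smooth functions of $(\tilde E,\bA)$. At $\bA=0$ they are the pressure and position in the mechanical equilibrium with total energy $\cE$ and $E_1=\tilde E$. Let $Q$ be a primitive of $dE_1+p\,dX$ along these equilibria. It is a smooth function of $E_1$ with positive derivative. In terms of $Q_0=Q(\tilde E)$, equation \eqref{first} becomes
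\begin{equation}\label{driven}
Q_0'=\mathbf a(Q_0,\bA)\cdot\bA'+\mathrm b(Q_0,\bA)\,\tilde q',
\end{equation}
where $\mathbf a$ and $\mathrm b$ are smooth, with bounds independent of $L$ and $n$, and $\mathrm b(\cdot,0)=1$.

\medskip\noindent{\it Step 3.} We will show that the first term in \eqref{driven} has a small integral. Write $\bA=\bA_0+\dots+\bA_{l_*}$. For $l<l_*$, the piece $\bA_l$ consists of the functions $K_L*A_U$ with $U=2^{-l}$. We add to $\bA_0$ the three components estimated in Step 2. The last piece consists of the functions $K_L*A^{<U}$ for the smallest $U$, which is of order $n^{-1/2}$. Let $\bA^{l}=\bA_l+\dots+\bA_{l_*}$ and $\bA^{l_*+1}=0$.

By Lemma \ref{dyad}, $\sum_l\sup_I|\bA_l|=o(1)$. For $l<l_*$, we have $\|\bA_l\|\le C2^{l/2}$ and $\|\bA_l'\|\le C2^{l/2}/L$. Use the last bound for the pieces with $2^{-l}\ge L^{-2/3}$, and Lemma \ref{dyad} (iii) for the sum of the others. We see that $(\bA^l)'$ is the sum of a function with $L^2(I)$ norm at most $C\min(2^{-l},L^{-2/3})$ and a function with bounded $L^1(I)$ norm. In particular, $\bA_{l_*}'$ is bounded in $L^1(I)$, because $T=O(n)$. Therefore
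\begin{equation}\label{area}
\begin{split}
\sum_l\int_I|\bA_l|\big(|(\bA^l)'|+|(\bA^{l+1})'|\big)
&\le C\sum_l2^{l/2}\min(2^{-l},L^{-2/3})+o(1)\\
&\le CL^{-1/3}+o(1).
\end{split}
\end{equation}

We remove the pieces one at a time. Define
\[
\mathbf a_l=\mathbf a(Q_l,\bA^l),\qquad Q_{l+1}=Q_l-\mathbf a_l\cdot\bA_l,\qquad r_l=Q_l'-\mathbf a_l\cdot(\bA^l)' .
\]
All $Q_l$ are within $o(1)$ of $Q_0$. We have $r_{l+1}-r_l=-\mathbf a_l'\cdot\bA_l+(\mathbf a_l-\mathbf a_{l+1})\cdot(\bA^{l+1})'$, so
\[
|r_{l+1}-r_l|\le C|\bA_l|\big(|r_l|+|(\bA^l)'|+|(\bA^{l+1})'|\big).
\]
By \eqref{driven}, $r_0=(1+o(1))\tilde q'$, while $r_{l_*+1}=Q_{l_*+1}'$. Summing over $l$ and using \eqref{area} and Step 1, we get $\int_I|Q_{l_*+1}'-\tilde q'|\le CL^{-1/3}+o(1)$. Hence, uniformly on $I$,
\[
|Q_0(t)-Q_0(T_0)-q(t)|\le CL^{-1/3}+o(1).
\]

\medskip\noindent{\it Step 4.} Let $\mathcal Q(y)=\kappa_1\Theta_1(y)+\int^yp$. Since $\cE\to\cE_0$, local equilibrium shows that the increments of $Q_0$ and $\mathcal Q(X)$ differ by $o(1)$. We apply Proposition \ref{heat} and let $L\to\infty$ after $n\to\infty$. Uniformly in $t\in[T_0,T]$,
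\begin{equation}\label{final}
\mathcal Q(X(t))-\mathcal Q(X(T_0))=\frac1n\int_{T_0}^t\Gamma(X)\big(\Theta_2(X)-\Theta_1(X)\big)\,ds+o(1).
\end{equation}
So the functions $s\mapsto X(\max(ns,t_n))$ are asymptotically equicontinuous on $[0,\lambda]$, and every limit solves \eqref{ode}. By the uniqueness noted in Remark \ref{rem} (ii), their distance from $y_n$ tends to 0. Since $\eps$ is arbitrary, Theorem \ref{th2} follows.

Finally, \eqref{final} and $t_n/n\to0$ give $X(t_n)-X(T_0)\to0$. So \eqref{start} and local equilibrium yield the inequality in Theorem \ref{th1} (ii). If the initial pressures are equal, we apply \eqref{avail} to the initial equilibrium and conclude that $X(t_n)\to X^0$.
\end{proof}

\end{document}
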